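\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\les}{\lesssim}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\bka}[1]{\langle #1 \rangle}

\begin{document}
\title{Stability of the sum of $K$ lumps for the KP-I equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a sum of $K$ receding lumps of the KP-I equation, with arbitrary distinct velocities, is orbitally stable in the energy norm. The initial perturbation is measured in the energy space with a logarithmic weight in the transverse variable. No weight is needed when the transverse velocities are well separated.
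\end{abstract}

\section{Introduction}

We consider the Kadomtsev--Petviashvili (KP-I) equation for a real function $u(t,z)$, $z=(x,y)\in\R^2$:
\begin{equation}\label{KP}
u_t+u_{xxx}-\pd_y Bu+(u^2)_x=0,\qquad B:=\pd_x^{-1}\pd_y .
\end{equation}
Here $B$ is the self-adjoint Fourier multiplier with symbol $\eta/\xi$. The equation models long, weakly two-dimensional water waves with strong surface tension.

The KP-I equation is completely integrable. We only use the conservation of $\int u^2$ and of the energy
\[
E(u)=\int u_x^2+(Bu)^2-\tfrac23u^3\,dz .
\]
The energy space $\cE$ has the norm $\norm f_\cE^2=\norm f_2^2+\norm{f_x}_2^2+\norm{Bf}_2^2$. It embeds in $H^{1/2}\subset L^4$. Since $\pd_y\int f^2dx=-2\int f_xBf\,dx$, we also have
\begin{equation}\label{trace}
\sup_y\norm{f(\cdot,y)}_{L^2_x}^2\le 2\norm{f_x}_2\norm{Bf}_2 .
\end{equation}
Ionescu, Kenig and Tataru \cite{IKT} proved that the flow on smooth data extends to a continuous map $\cE\to C([-T,T];\cE)$ for every $T$. These are the solutions we consider. They conserve $\int u^2$ and $E$, and are bounded in $\cE$ uniformly in time.

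Equation \eqref{KP} is invariant under the boosts
\begin{equation}\label{boost}
u(t,x,y)=\tilde u(t,\,x+by+b^2t,\,y+2bt),
\end{equation}
which turn $B\tilde u$ into $Bu-bu$. Its solitons, the \emph{lumps}, are $Q_{b,c}(z-z_0-tV(b,c))$, where $b\in\R$, $c>0$, and
\[
Q_{b,c}(z)=6\,\pd_x^2\log\big(c(x+by)^2+c^2y^2+3\big),\qquad V(b,c)=(c+b^2,\,-2b).
\]
The profile $Q=Q_{b,c}$ satisfies
\begin{equation}\label{Qeq}
\int Q_xh_x+(BQ-bQ)(Bh-bh)+cQh=\int Q^2h\qquad(h\in\cE).
\end{equation}
The functions $Q$, $BQ$ and their derivatives in $z$ and $b$ are $O(\bka z^{-2})$. There are also explicit $K$-lump solutions \cite{MZBIM,SA}, which split into $K$ lumps as $t\to\pm\infty$.

De Bouard and Saut \cite{dBS} proved that the set of ground states of \eqref{KP} is stable, and Liu and Wei \cite{LW} proved the orbital stability of a single lump. We treat any number of lumps. Fix $K$ \emph{distinct} points $(b_k,c_k)\in\R\times(0,\infty)$, and put $V_k=V(b_k,c_k)$. If
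\begin{equation}\label{sep}
|c_j-c_k|<(b_j-b_k)^2\qquad\text{for all } j\ne k,
\end{equation}
set $\om(Y)=1$. Otherwise set $\om(Y)=\log(e+Y^2)$. For $t\ge1$ let
\[
\norm f_{\cE_t}^2=\norm f_\cE^2+\int\om(y/t)f^2\,dz .
\]

\begin{theorem}[Orbital stability of the sum of $K$ lumps]\label{main}
There exist $T_0,A_0,\al_0>0$ and $\theta_0\in(0,1)$ with the following property. Let $T>T_0$ and $0<\al<\al_0$, and let $u$ be a solution of \eqref{KP} such that
\begin{equation}\label{data}
\Big\|u(T)-\sum_{k=1}^KQ_{b_k,c_k}(\cdot-z_k^0)\Big\|_{\cE_T}\le\al,\qquad |z_k^0-TV_k|\le\al T,
\end{equation}
for some $z_1^0,\dots,z_K^0\in\R^2$. Then there are $C^1$ functions $z_k(t)$ such that, for all $t\ge T$,
\[
\Big\|u(t)-\sum_{k=1}^KQ_{b_k,c_k}(\cdot-z_k(t))\Big\|_{\cE}+\sum_{k=1}^K|\dot z_k(t)-V_k|\le A_0(\al+T^{-\theta_0}).
\]
\end{theorem}

\begin{corollary}[Stability of $K$-lump solutions]\label{cor}
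Let $\cU$ be a $K$-lump solution with parameters $(b_k,c_k)$. For each $\epsilon>0$ there are $T,\al'>0$ such that $\norm{u(0)-\cU(0)}_{\cE_1}\le\al'$ implies
\[
\sup_{|t|\le T}\norm{u(t)-\cU(t)}_\cE\le\epsilon,\qquad
\sup_{|t|\ge T}\Big\|u(t)-\sum_kQ_{b_k,c_k}(\cdot-z_k(t))\Big\|_\cE\le\epsilon
\]
for some $C^1$ functions $z_k$ with $|\dot z_k-V_k|\le\epsilon$.
\end{corollary}

Under \eqref{sep}, which holds for instance when all the $c_k$ are equal, both statements are in the pure energy space. In the other cases we do not know whether the logarithmic weight on the initial perturbation can be removed.

Stability in the energy space of sums of solitons was proved by Martel, Merle and Tsai for gKdV \cite{MMT1}. They also treated some NLS equations \cite{MMT2}, with a nonlinearity flat at the origin and under a condition like \eqref{sep}. Gustafson, Takaoka and Tsai \cite{GTT} and Kenig and Martel \cite{KM} extended the method to the Benjamin--Ono equation, which is nonlocal and has algebraically decaying solitons. That equation is now understood much more fully through its integrable structure \cite{BKV1,BKV2,GGM}. KP-I has the same two features, but to our knowledge no nonlinear stability result was known for $K\ge2$ lumps. We follow the plan of \cite{MMT1,GTT}, which combines the energy method of Weinstein \cite{W86} with an almost monotone functional. There are three new difficulties.

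First, the mass on one side of a moving line is not monotone. With $p=\eta/\xi$, linear waves have velocity $(X,Y)=(p^2-3\xi^2,-2p)$. These velocities fill the region $s\le0$, where
\[
s:=X-Y^2/4,
\]
and this region lies in no half-plane. Lumps, on the other hand, have $s=c>0$. We therefore cut along the parabolas $s=\mathrm{const}$, with $(X,Y)=z/t$. Some mass crosses these curves in the wrong direction, and we pay for it with the decay of $\int(Bu+Yu/2)^2$. This works for all distinct velocities. The variable $s$ is familiar from small data asymptotics \cite{HIT}, and virial identities for KP equations were used in \cite{Saut,MMPP}.

Second, that decay holds only up to a cubic term without sign. The cubic term is not perturbative, because there are lumps of arbitrarily small energy. Proposition \ref{pressure} shows that, for every solution, it cannot dominate on large space-time regions. The proof uses a convex functional adapted to the solution. The idea goes back to Graf \cite{Graf} and Derezi\'nski \cite{Der} in $N$-body scattering. Virial multipliers built from the mass distribution have recently been used for NLS blow-up by Yang \cite{Yang}.

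Third, the energy does not control the flux of the transverse momentum $uBu$, either at high or at low frequency. We truncate at both ends. The high frequency error is handled by short-time Strichartz estimates, as in \cite{KT,Kenig}, and a commutator estimate in the spirit of \cite{CET}.

\section{The stability proof}

This section derives Theorem \ref{main} from several lemmas, which are proved in Section 3. Let $u$ satisfy \eqref{data}. We write $(X,Y)=(x/t,y/t)$, $Y_k=-2b_k$ and $c_0=\frac12\min_kc_k$. The parameters are chosen in the following order: a small $\delta$, then a small $r_1$, then $\al_0$ and $T_0$. Implicit constants may depend on the $(b_k,c_k)$ and on $\delta$.

\subsection{Choice of the weights}

For a function $a(X,Y)$, let $a^\sharp=a_Y+\frac Y2a_X$ be its derivative in $Y$ at fixed $s$.

\begin{lemma}[Weights]\label{weights}
For small $\delta>0$ there is $r_0>0$ such that, for each choice of signs $\mathbf e\in\{\pm1\}^K$, there are smooth functions $F(Y)$, $a(X,Y)$, $\mu(X,Y)$ with the following properties. Put
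\[
m:=YF'-F-(F')^2+a .
\]
\begin{enumerate}
\item[(i)] $0\le F''\les\bka Y^{-2}$ and $c_0\le m\les\om(Y)$. The functions $F'$, $F'''$, $F''''$, $a$, $\bka Xa_X$, $\bka Ya_Y$, $a_{XX}$, $a_{XXX}$, $\nabla\mu$ and $\nabla m$ are bounded.
\item[(ii)] On the disc $|(X,Y)-V_k|\le r_0$, the function $a$ is constant and $m=c_k+\delta e_k+\gamma_k(Y)$. There $F'$ and $\gamma_k$ do not depend on $\mathbf e$, and
\[
(F'(Y)+b_k)^2\les\gamma_k(Y)\les(Y-Y_k)^2 .
\]
\item[(iii)] $a_X\ge0$, $0\le\mu\le4F''$ and $\mu\les a_X$. On the support of $\nabla a$ we have $c_0\le s\les\bka Y^2$. For all real $q,v$,
\begin{equation}\label{CS}
a_Xq^2-2a^\sharp vq\le\mu q^2+\tfrac12\,s\,a_Xv^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\subsection{Decomposition of the solution}

\begin{lemma}[Decomposition]\label{decomp}
Let $r_1\le r_0/2$ be small, and let $\al$ and $1/T$ be small compared with $r_1$. There are $T^*\in(T,\infty]$ and $C^1$ functions $z_k=(x_k,y_k)$ on $[T,T^*)$ such that, with
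\[
\beta_k=-F'(y_k/t),\qquad R_k=Q_{\beta_k,c_k}(\cdot-z_k),\qquad R=\sum_kR_k,\qquad \e=u-R,
\]
we have $\int\e\,\nabla R_k=0$ for all $k$, and
\begin{equation}\label{boot}
\norm{\e(t)}_\cE+\sum_k|z_k(t)/t-V_k|<r_1 .
\end{equation}
If $T^*<\infty$, the left side of \eqref{boot} tends to $r_1$ as $t\to T^*$. Moreover,
\begin{gather}
\norm{\e(T)}_{\cE_T}+\sum_k|z_k(T)/T-V_k|\les\al,\label{init}\\
|\dot z_k-V_k|\les\norm\e_\cE+|\beta_k-b_k|+t^{-1}.\label{speed}
\end{gather}
\end{lemma}

By Lemma \ref{weights}(ii), the decomposition does not depend on $\mathbf e$. We may assume that $r_1$ is so small that $|z_j-z_k|\gtrsim t$ for $j\neq k$ and $|\beta_k-b_k|\le1$.

\subsection{Almost monotonicity}

Define the symmetric bilinear form
\[
\cJ(t;f,h)=\int F'(Y)(fBh+hBf)+(YF'-F+a)fh\,dz,
\]
and write $\cJ(t;f)=\cJ(t;f,f)$. The Lyapunov functional is
\begin{equation}\label{Gdef}
\cG(t):=E(u)+\cJ(t;u)=\int u_x^2+(Bu+F'u)^2+mu^2-\tfrac23u^3\,dz .
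\end{equation}

Fix a smooth even function $\chi$ with $0\le\chi\le1$, $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $[-2,2]$. Put
\[
L_\ka=\chi(D_x/\ka),\qquad H_\ka=1-L_\ka,\qquad P_N=\chi(D_x/N)\chi(D_y/N).
\]
The flux of $uBu$ in the $y$ direction is essentially the ``pressure'' $2(Bu)^2-\frac13u^3$. The key estimate says that its large-scale averages are almost nonnegative. It needs neither smallness nor closeness to lumps.

\begin{proposition}[Averaged pressure]\label{pressure}
There are absolute constants $C$ and $\theta_1\in(0,1)$ such that the following holds. Let $u\in C(\R;\cE)$ solve \eqref{KP}, with $\sup_t\norm{u(t)}_\cE\le\cM$ and $\cM\ge1$. Let $D\ge1$, $0<\ka\le1/D$ and $v=H_\ka u$. If $J$ is a bounded interval and $g:J\times\R^2\to[0,1]$ has Lipschitz constant at most $1/D$, then
\[
\int_J\int g\,\big(2(Bv)^2-\tfrac13v^3\big)\,dz\,dt\ge-C\big(\cM^6D^{-\theta_1}|J|+D\big).
\]
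\end{proposition}

We set $\theta_0=\theta_1/40$ and $\al_*=\al+T^{-\theta_0}$.

\begin{lemma}[Almost monotonicity]\label{mono}
If $r_1$ is small and $T$ is large, then for every $\mathbf e$ and every $t\in[T,T^*)$,
\[
\cG(t)-\cG(T)\le C\al_*^2+C\al_*\norm{\e(t)}_\cE .
\]
\end{lemma}

\subsection{Decomposition of the energy}

The numbers $M_k=\int R_k^2$ and $S_k=\frac13\int R_k^3$ depend only on $c_k$. Put $n_k(t)=2\int R_k\e$, write $\gamma_k(t)$ for $\gamma_k(y_k(t)/t)$, and let
\[
\mathcal Q_t(\e)=\int\e_x^2+(B\e+F'\e)^2+m\e^2-2R\e^2\,dz .
\]

\begin{lemma}[Energy decomposition]\label{energy}
For $t\in[T,T^*)$,
\[
\cG(t)=\sum_k\Big[S_k+(\delta e_k+\gamma_k(t))(M_k+n_k(t))\Big]+\mathcal Q_t(\e)+O\big(\norm\e_\cE^3+t^{-1/2}\big).
\]
\end{lemma}

\subsection{Lower bound on the quadratic form and end of the proof}

\begin{lemma}[Positivity]\label{coer}
If $\delta$ is small and $T$ is large, there are $\lambda_1,C_1>0$ such that
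\[
\mathcal Q_t(\e)\ge\lambda_1\norm\e_\cE^2-C_1\sum_kn_k^2\qquad\text{on }[T,T^*).
\]
\end{lemma}

Fix $t\in[T,T^*)$, let $d_k=n_k(t)-n_k(T)$, and choose $\mathbf e$ so that $e_kd_k=|d_k|$. By \eqref{init} we have $|n_k(T)|\les\al$ and $|\mathcal Q_T(\e(T))|+\gamma_k(T)\les\al^2$. For small $r_1$ we have $M_k+n_k\ge M_k/2$. Lemmas \ref{mono}, \ref{energy} and \ref{coer} then give
\[
\lambda_1\norm{\e(t)}_\cE^2+\sum_k\Big(\delta|d_k|+\tfrac12M_k\gamma_k(t)\Big)
\le C\Big(\al_*^2+\al_*\norm{\e(t)}_\cE+\norm{\e(t)}_\cE^3+\sum_kd_k^2\Big).
\]
Since $\norm{\e}_\cE+|d_k|\les r_1$, the last two terms are absorbed on the left when $r_1$ is small. Also $(\beta_k-b_k)^2\les\gamma_k(t)$. Hence
\[
\norm{\e(t)}_\cE+\sum_k|\beta_k(t)-b_k|\les\al_* .
\]
Now \eqref{speed} and \eqref{init} give $|\dot z_k-V_k|+|z_k/t-V_k|\les\al_*$. If $\al_0$ and $1/T_0$ are small, the left side of \eqref{boot} stays below $r_1/2$, so $T^*=\infty$. Finally, $\norm{Q_{\beta_k,c_k}-Q_{b_k,c_k}}_\cE\les|\beta_k-b_k|$. This proves Theorem \ref{main}.\qed

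\section{Proofs of lemmas}

\subsection{Choice of the weights}

\begin{proof}[Proof of Lemma \ref{weights}]
Suppose first that \eqref{sep} holds. Take $a=\mu=0$ and
\[
l_k(Y)=-b_kY-(b_k^2+c_k+\delta e_k).
\]
For $j\ne k$ and small $\delta$,
\[
l_k(Y_k)-l_j(Y_k)=(b_k-b_j)^2-(c_k-c_j)+O(\delta)>0 .
\]
Let $F$ be the convolution of $\max_kl_k$ with a nonnegative even mollifier of small width $r$. Then $F$ is convex, $F''$ has compact support, and $F=l_k$ near $Y_k$. So (ii) holds with $\gamma_k=0$. At each $Y$ there are weights $\pi_k\ge0$ with sum $1$ such that
\[
F'=-\sum\pi_kb_k,\qquad YF'-F=\sum\pi_k(b_k^2+c_k+\delta e_k)+O(r).
\]
By Jensen's inequality, $m\ge2c_0-\delta-Cr\ge c_0$.

Now consider the general case. Fix a smooth $\zeta_0:\R\to(0,1]$, equal to $1$ on $[-1,1]$ and to $Y^{-2}$ for $|Y|\ge2$. Put $\zeta(Y)=\zeta_0(Y/Y_*)$, with $Y_*>\max|Y_k|$ large. Then $(\zeta'/\zeta)^2\le CY_*^{-2}\zeta$ with $C$ absolute.

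Let $F_0''=\zeta/2$ and $F_0(0)=F_0'(0)=0$. Choose $G\in C_c^\infty(-Y_*,Y_*)$ with $G\ge0$ and $|G''|\le1/10$, such that $G=\varsigma(Y-Y_k)^2$ near each $Y_k$ for some small $\varsigma>0$. Set $F=F_0-G$. Then
\begin{equation}\label{Fpp}
4F''\ge\tfrac85\zeta .
\end{equation}
On $[-Y_*,Y_*]$ we have $F_0=Y^2/4$, and therefore
\[
YF'-F-(F')^2=G-(G')^2 .
\]
This is nonnegative, since $(G')^2\le2\norm{G''}_\infty G$. Near $Y_k$ it equals $\gamma_k:=\varsigma(1-4\varsigma)(Y-Y_k)^2$, while $F'+b_k=(\frac12-2\varsigma)(Y-Y_k)$. For $|Y|\ge Y_*$, the derivative of $YF'-F-(F')^2$ is $F''(Y-2F')$, which has the sign of $Y$ and is $O(\bka Y^{-1})$. Thus $0\le m-a\les\log(e+Y^2)$.

Choose smooth bump functions $\vartheta_k(X,Y)$, equal to $1$ near $V_k$, with disjoint compact supports in $\{s>c_0,\ |Y|<Y_*\}$. Choose a smooth function $A\ge c_0$ with $0\le A'\le3/2$ and $A'$ supported in $[c_0,\max c_k+1]$, such that $A$ is identically equal to $c$ near each of the points $c=c_k\pm\delta$. Define
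\[
\sigma=s\,\zeta(Y)+\delta\sum_ke_k\vartheta_k,\qquad a=A(\sigma),\qquad
\mu=A'(\sigma)\Big(\sigma_X+\frac{2(\sigma^\sharp)^2}{s\,\sigma_X}\Big).
\]
At $V_k$ we have $s=c_k$, so $a=c_k+\delta e_k$ near $V_k$. This gives (ii). On the support of $A'(\sigma)$ we have $c_0\le s\les\bka Y^2$, and \eqref{CS} is Young's inequality.

On the supports of the $\vartheta_k$ we have $\zeta=1$, $\sigma_X=1+O(\delta)$ and $\sigma^\sharp=O(\delta)$. Elsewhere $\sigma_X=\zeta$, and the bracket in $\mu$ equals $\zeta+2\sigma(\zeta'/\zeta)^2$. So for large $Y_*$ and small $\delta$ we get $\mu\les a_X$ and $\mu\le\frac85\zeta$. With \eqref{Fpp} this gives (iii). The bounds in (i) follow from $|\zeta^{(i)}|\les\bka Y^{-2-i}$ and the bound on $s$.
\end{proof}

\subsection{Decomposition of the solution}

\begin{proof}[Proof of Lemma \ref{decomp}]
Regard $\beta_k$ and $R_k$ as functions of $(t,z_k)$, and consider
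\[
\Phi(t,u,z_1,\dots,z_K)=\big(\bka{u-R,\nabla R_k}\big)_{k=1}^K\in\R^{2K},\qquad u\in H^{-2}.
\]
This map is smooth. Since $\pd_{y_k}\beta_k=O(1/t)$, its Jacobian in $(z_k)$ is block diagonal up to an error $O(\norm{u-R}_2+1/t)$. The blocks are the Gram matrices of $\pd_xQ_{\beta_k,c_k}$ and $\pd_yQ_{\beta_k,c_k}$, which are uniformly invertible.

At $t=T$ and $z_k=z_k^0$ we have $|\beta_k-b_k|\les\al$, hence $\norm{u(T)-R}_{\cE_T}\les\al$. The inverse function theorem gives a zero of $\Phi$ with $|z_k(T)-z_k^0|\les\al$, and \eqref{init} follows. Since $u\in C^1(\R;H^{-2})$, the implicit function theorem continues this zero as a $C^1$ function of $t$.

Write \eqref{KP} as $u_t=\mathcal N(u)$. The map $\mathcal N:\cE\to H^{-2}$ is Lipschitz on bounded sets, and $\mathcal N(R_k)=-V(\beta_k,c_k)\cdot\nabla R_k$. Since $\norm{R_jR_k}_2\les t^{-2}$ for $j\ne k$,
\[
\e_t=\sum_k\Big[(\dot z_k-V(\beta_k,c_k))\cdot\nabla R_k-\dot\beta_k\,\pd_bR_k\Big]+O_{H^{-2}}(\norm\e_\cE+t^{-2}),
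\]
where $|\dot\beta_k|\les(1+|\dot z_k|)/t$. Differentiating the orthogonality conditions gives \eqref{speed}. In particular $\dot z_k$ is bounded, so the continuation is possible until equality holds in \eqref{boot}.
\end{proof}

\subsection{Commutator estimates and balance laws}

In this subsection $u\in C(\R;\cE)$ is any solution of \eqref{KP} that is bounded in $\cE$. Constants depend on this bound.

\begin{lemma}\label{holder}
For every bounded interval $J$, $\ \int_J\norm{u(t)}_{C^{1/40}(\R^2)}\,dt\les1+|J|$.
\end{lemma}

\begin{proof}
Let $U(t)$ be the linear KP-I group. We use the Strichartz estimate \cite{Saut}
\[
\norm{U(t)f}_{L^q_tL^r_z}\les\norm f_2,\qquad \tfrac1q+\tfrac1r=\tfrac12,\quad 2\le r<\infty,
\]
with $r=48$. Let $u_M$, for dyadic $M\ge1$, be the smooth Littlewood--Paley piece of $u$ on $1+|\xi|+|\eta|^{1/2}\sim M$. Since $\xi^2+\eta^2/\xi^2\ge2|\eta|$, we have $\norm{u_M}_2\les M^{-1}$. Bernstein's inequality gives $\norm{u_M}_4\les M^{-1/4}$. Hence $\norm{(u^2)_M}_2\les M^{-1/4}$ and $\norm{\pd_x(u^2)_M}_2\les M^{3/4}$.

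By Duhamel's formula, $\norm{u_M}_{L^qL^r}\les M^{-1}$ on each time interval of length $M^{-7/4}$. On a unit interval this gives $\norm{u_M}_{L^qL^r}\les M^{7/(4q)-1}\le M^{-1/8}$. Another use of Bernstein's inequality gives $\norm{u_M}_{L^qL^\infty}\les M^{-1/16}$. Finally, $\norm u_{C^{1/40}}\les\sum_MM^{1/20}\norm{u_M}_\infty$.
\end{proof}

The function $\bar u=P_Nu$ solves \eqref{KP} with right side
\[
f=(\bar u^2)_x-P_N(u^2)_x=2(\bar u-u)\bar u_x+2[u,P_N]u_x .
\]
Both terms are bounded in $L^2$ by $CN^{-1/40}\norm u_{C^{1/40}}\norm{u_x}_2$. Thus
\begin{equation}\label{force}
\int_J\norm{f}_2\,dt\les N^{-1/40}(1+|J|).
\end{equation}

\begin{lemma}[Balance laws]\label{balance}
Let $0<\ka\le1\le N$, $v=H_\ka P_Nu$ and $w=Bv$. Let $h(t,z)$ be smooth and bounded, together with the derivatives appearing below. Put $h^*(t,y)=\sup_x(|h|+\ka^{-1}|h_x|)$. Then
\begin{align}
\frac d{dt}\int hv^2&=\int h_tv^2+h_x\big(w^2-3v_x^2+\tfrac43v^3\big)+h_{xxx}v^2-2h_yvw+\rho_1,\label{mass}\\
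\frac d{dt}\int hvw&=\int h_tvw-h_y\big(2w^2-\tfrac13v^3\big)+\rho_2,\label{mom}
\end{align}
where
\begin{align*}
|\rho_1|&\les\ka^{3/2}\int h^*\bar u^2+\norm h_\infty\norm f_2,\\
|\rho_2|&\les\big(\norm h_\infty+\ka^{-1}\norm{\nabla h}_\infty\big)\big(\ka^{3/2}+\norm f_2\big)+\ka^{-2}\big(\norm{h_{yyy}}_\infty+N^2\norm{h_x}_\infty\big).
\end{align*}
\end{lemma}

\begin{proof}
The function $v$ is $C^1$ in time with values in $H^\infty$. With $l=L_\ka\bar u$ it solves
\[
v_t+v_{xxx}-w_y=\pd_x\big(-v^2-2vl+r\big)+H_\ka f,\qquad r=L_\ka(\bar u^2)-l^2 .
\]
Let $n(y)=\norm{\bar u(\cdot,y)}_{L^2_x}$. By \eqref{trace}, $n$ is bounded in $L^2\cap L^\infty$. Bernstein's inequality in $x$, together with $l_y=\pd_xL_\ka B\bar u$, gives
\begin{equation}\label{bern}
\begin{gathered}
\ka\norm l_{L^\infty_x}+\norm{l_x}_{L^\infty_x}\les\ka^{3/2}n,\qquad
\norm{l_y}_{L^\infty_x}\les\ka^{3/2}\norm{B\bar u}_{L^2_x},\\
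\ka\norm r_{L^2_x}+\norm{r_x}_{L^2_x}\les\ka^{3/2}n^2 .
\end{gathered}
\end{equation}

For \eqref{mass}, use $2vw_y=(2vw)_y-(w^2)_x$ and integrate by parts. The linear terms and $-(v^2)_x$ give the stated integral. The rest is
\[
\rho_1=2\int(h_xl-hl_x)v^2+2\int hv\,(r_x+H_\ka f),
\]
which we estimate by \eqref{bern}.

For \eqref{mom}, put $\phi=\pd_x^{-1}v$, so that $w=\phi_y$. The linear part of the equation contributes to $(vw)_t$ the quantity
\[
\pd_y\big(2w^2-\tfrac12(\phi^2)_{yy}\big)+\pd_x\big(\phi\,\pd_yBw-v_{xx}w+v_xw_x-vw_{xx}\big).
\]
We have $\norm\phi_2\les\ka^{-1}$, and the last bracket is $O(\ka^{-2}N^2)$ in $L^1$.

A term $\Gamma_x$ in $v_t$ produces the term $\Gamma_y$ in $w_t$, and so contributes
\[
-\int(2hv_y+h_xw+h_yv)\,\Gamma .
\]
For $\Gamma=-v^2$, $\Gamma=-2vl$ and $\Gamma=r$, this equals, respectively,
\[
\int\tfrac13h_yv^3+h_xwv^2,\qquad \int2h_xwvl-2hv^2l_y,\qquad\int2hwr_x+(h_xw-h_yv)r .
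\]
The first integrand contains the cubic term of \eqref{mom}. All the other terms are acceptable, by \eqref{bern} and $\norm v_4\les1$. Finally, $H_\ka f$ contributes
\[
\int f\,H_\ka\big(2hw+\pd_x^{-1}(h_yv-h_xw)\big),
\]
and $H_\ka\pd_x^{-1}$ has norm at most $\ka^{-1}$.
\end{proof}

Take $h=h(y)$ in \eqref{mass}, and let $N\to\infty$ and then $\ka\to0$. We obtain
\begin{equation}\label{yflux}
\frac d{dt}\int h(y)u^2=-2\int h'(y)\,uBu .
\end{equation}
By truncation this extends to $h\ge0$ with bounded derivative. It also holds for the linear equation. Applying it with $h=\om(y/t)$ on the interval $[T,t]$, we find, for the solution in Theorem \ref{main} and for any $f\in\cE_T$,
\begin{equation}\label{wbound}
\norm{u(t)}_{\cE_t}\les1,\qquad\norm{U(t-T)f}_{\cE_t}\les\norm f_{\cE_T}\qquad(t\ge T).
\end{equation}

\subsection{The averaged pressure}

\begin{proof}[Proof of Proposition \ref{pressure}]
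The rescaling $\varrho^2u(\varrho^3t,\varrho x,\varrho^2y)$ with $\varrho=\cM^{-2}$ reduces the norm to at most $1$. It preserves the space-time integral, decreases $\ka$ and the Lipschitz constant, and multiplies $|J|$ by $\cM^6$. So we may assume $\cM=1$, and also that $D$ is large. Set
\[
\ell=D^{1/200},\qquad\ka_1=\ell^{-6/7},\qquad\lambda=\ell^{-21/20},\qquad\tau=\ell^{11/10},\qquad N=\ell^{80}.
\]

\medskip\noindent\emph{Step 1. Reductions.}
The operator $P=H_{\ka_1}P_N$ is a contraction on $L^2$, and $Pv=Pu$. It is convolution with a measure whose moment of order $1/2$ is $O(\ka_1^{-1/2})$. Since $|\sqrt{g(z)}-\sqrt{g(z')}|\le(|z-z'|/D)^{1/2}$, we have $\norm{[P,\sqrt g]}_{L^2\to L^2}\les(\ka_1D)^{-1/2}$. Hence
\[
\int g(BPu)^2\le\int g(Bv)^2+C(\ka_1D)^{-1/2}.
\]
Bernstein's inequality in $x$, \eqref{trace} and $\cE\subset H^{1/2}\subset L^4$ give $\norm{v-Pu}_3\les\ka_1^{1/6}+N^{-1/6}$. It is therefore enough to prove the estimate for $Pu$. From now on $v=Pu$ and $w=Bv$.

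Note that $\int w^2+|v|^3\les1$. Extend $g$ to all times, constant in $t$ on each side of $J$. Replacing $1_J$ by its convolution with $\tau^{-2}(\tau-|t|)_+$ costs $O(\tau)$, and $\tau\le D$. On a time window of length $2\tau$ we may freeze $g$ in time, mollify it at unit scale and add $\ell^{-1/40}$ to it. This changes the spatial integral by $O(\ell^{-1/40})$. After a time translation, it remains to prove that
\begin{equation}\label{goal}
\int_{-\tau}^\tau(\tau-|t|)\int g\,(2w^2-\tfrac13v^3)\,dz\,dt\ge-C\tau^2\ell^{-\theta}
\end{equation}
for some absolute $\theta>0$. Here $g=g(z)$ satisfies $\ell^{-1/40}\le g\le2$, and its derivatives of orders $1$ to $3$ are $O(1/D)$.

\medskip\noindent\emph{Step 2. A potential.}
Let $k_\ell(y)=\ell^{-1}k(y/\ell)$, where $k\ge0$ is smooth, even, supported in $[-1,1]$ and of integral $1$. Define functions of $(t,y)$ by
\[
\rho=k_\ell*\!\int gv^2dx,\qquad j=-2k_\ell*\!\int gvw\,dx,\qquad S=2k_\ell*\!\int g(2w^2-\tfrac13v^3)\,dx .
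\]
Put $f_1=\rho_t+j_y$ and $f_2=j_t+S_y$. Apply Lemma \ref{balance} with the cut-off $\ka_1$ and with $h=\ell^ig\cdot(k_\ell^{(i)}*\psi)$, where $|\psi(y)|\le1$ and $i=0,1,2$. We have $|\nabla h|\les\ell^{-1}\le\ka_1$, and
\[
\ka_1^{3/2}=\ka_1^{-2}\ell^{-3}=\ell^{-9/7},\qquad \ka_1^{-2}N^2D^{-1}\le\ell^{-9/7},\qquad N^{-1/40}=\ell^{-2}.
\]
By duality and \eqref{force},
\[
\int_{-\tau}^\tau\norm{\pd_y^if_1}_{L^1_y}+\norm{\pd_y^if_2}_{L^1_y}\,dt\les\tau\ell^{-i-9/7}.
\]

Choose $W_0(y)$ and $W_1(y)$ with $W_0''=\rho(0)$ and $W_1'=-j(0)$, and set
\[
W(t,y)=W_0(y)+tW_1(y)+\int_0^t(t-t')S(t',y)\,dt' .
\]
Then $W_{tt}=S$, the function $W$ grows at most linearly in $y$, and
\[
\rho-W_{yy}=\int_0^tf_1\,dt'-\int_0^t(t-t')\,\pd_yf_2\,dt' .
\]
For $|t|\le\tau$, the right side is $O(\tau^2\ell^{-1-9/7})=O(\ell^{-3/35})$ in $L^1_y$, and its $y$ derivative is $O(\ell^{-1-3/35})$ in $L^1_y$. Since $3/35>1/20$,
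\begin{equation}\label{Wyy}
\norm{W_{yy}}_{L^1_y}\les1,\qquad|\rho-W_{yy}|\le\lambda .
\end{equation}

\medskip\noindent\emph{Step 3. An envelope.}
For fixed $t$, let $\widetilde W-\lambda y^2/2$ be the concave envelope of $W-\lambda y^2/2$. Equivalently, $\widetilde W(t,y)$ is the supremum of
\begin{equation}\label{env}
\pi_1W(t,y_1)+\pi_2W(t,y_2)-\tfrac\lambda2(y-y_1)(y_2-y)
\end{equation}
over all $y_1\le y\le y_2$ and $\pi_1,\pi_2\ge0$ with $\pi_1+\pi_2=1$ and $\pi_1y_1+\pi_2y_2=y$. Put $Z=\widetilde W-W\ge0$.

Since $W-\lambda y^2/2$ tends to $-\infty$ quadratically, the components of $\{y:Z>0\}$ are bounded intervals $I$. On each of them $Z_{yy}=\lambda-W_{yy}$, and $Z=Z_y=0$ at the endpoints. Thus $\lambda|I|=\int_IW_{yy}$, and \eqref{Wyy} gives
\begin{equation}\label{Z}
|\{y:Z>0\}|\les\lambda^{-1},\qquad Z\les\lambda^{-1},\qquad\int Z\,dy\les\lambda^{-2}.
\end{equation}
The supremum in \eqref{env} is attained at the endpoints of $I$ if $y\in I$, and at $y_1=y_2=y$ if $Z(t,y)=0$.

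Now let $\bar y$ be a point with $Z(t,\bar y)=0$. For every $d>0$,
\[
\int(d-|y-\bar y|)_+W_{yy}\,dy=W(t,\bar y+d)+W(t,\bar y-d)-2W(t,\bar y)\le\lambda d^2,
\]
because $W\le\widetilde W$, with equality at $\bar y$, and $\widetilde W-\lambda y^2/2$ is concave. Letting $d\to0$ and using \eqref{Wyy}, we get $\rho(t,\bar y)\le2\lambda$. Taking $d=4\ell$ and using $g\ge\ell^{-1/40}$, we get
\[
\int_{|y-\bar y|\le2\ell}v^2\,dz\le\ell^{1/40}\int_{|y-\bar y|\le3\ell}\rho\,dy\les\ell^{1/40}\lambda\ell=\ell^{-1/40}.
\]
We also have $\norm v_{C^{1/40}}\les\norm u_{C^{1/40}}$. Comparing $v$ with its averages on discs of radius $\ell^{-1/160}$, we find, with $\theta=1/6400$,
\[
\sup_{|y-\bar y|\le\ell}|v|\le\epsilon(t):=C\ell^{-\theta}\big(1+\norm{u(t)}_{C^{1/40}}\big).
\]
Dropping the positive term $w^2$ in $S$, we conclude that
\begin{equation}\label{contact}
S(t,\bar y)\ge-\epsilon(t)\rho(t,\bar y)\ge-2\lambda\epsilon(t).
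\end{equation}

\medskip\noindent\emph{Step 4. Convexity in time.}
Fix $y$. The functions \eqref{env} are $C^2$ in $t$, with second derivatives $\pi_1S(t,y_1)+\pi_2S(t,y_2)$, which are uniformly bounded. Hence their supremum $\widetilde W(\cdot,y)$ is semiconvex. It is twice differentiable at almost every $t$. At such a $t$, its second derivative is at least that of a function \eqref{env} attaining the supremum. The singular part of $\widetilde W_{tt}$ is nonnegative. So \eqref{contact} gives, in the sense of distributions in $t$,
\[
\widetilde W_{tt}\ge-\epsilon(t)\big(\rho+2\lambda1_{\{Z>0\}}\big).
\]
Since $W=\widetilde W-Z$ and $Z(0,y)\ge0$,
\begin{align*}
\int_{-\tau}^\tau(\tau-|t|)S\,dt&=W(\tau,y)+W(-\tau,y)-2W(0,y)\\
&\ge-\int_{-\tau}^\tau(\tau-|t|)\,\epsilon(t)\big(\rho+2\lambda1_{\{Z>0\}}\big)dt-Z(\tau,y)-Z(-\tau,y).
\end{align*}
Integrate in $y$, and use \eqref{Z} and Lemma \ref{holder}. The result is at least $-C\tau^2\ell^{-\theta}-C\lambda^{-2}$. Since $\lambda^{-2}=\tau^2\ell^{-1/10}$, this proves \eqref{goal}.
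\end{proof}

\subsection{Almost monotonicity}

\begin{proof}[Proof of Lemma \ref{mono}]
Since $E$ is conserved, we only have to estimate $\cJ(t;u)$. Put
\[
t_n=2^nT,\qquad\ka_n=t_n^{-3/4},\qquad v^n=H_{\ka_n}u,\qquad\nu=\theta_1/20=2\theta_0 .
\]
We use $v^n$ on $[t_n,t_{n+1}]$, and then estimate the jumps at the times $t_n$.

We first record a bound on the low frequencies of the lumps. We have $|y_k|\les t$, and the $L^1_x$ norms of $R_k$, $\pd_xR_k$ and $BR_k$ are $O(\bka{y-y_k}^{-1})$. So if $L$ is a bounded multiplier in $\xi$ supported in $|\xi|\les\ka$, then
\begin{equation}\label{Rlow}
\norm{LR}_{\cE_t}\les\ka^{1/2}.
\end{equation}

\medskip\noindent\emph{Step 1. One dyadic interval.}
Let $t_n\le t'\le t_{n+1}$ and $t'<T^*$. We claim that
\begin{equation}\label{step1}
\cJ(t';v^n)-\cJ(t_n;v^n)\le Ct_n^{-\nu}.
\end{equation}
Apply \eqref{mom} with $h=2F'(y/t)$, apply \eqref{mass} with $h=YF'-F+a$, and let $N\to\infty$. If $YF'-F$ is unbounded, first multiply it by $\chi(y/d)$, and let $d\to\infty$ after $N$. This is justified by \eqref{wbound}. Write
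\[
v=v^n,\qquad q=Bv+\tfrac12Yv,\qquad\Pi=2q^2-\tfrac13v^3 .
\]
The terms containing $F$ add up to $-2F''\Pi/t$. The terms containing $a$ add up to
\[
t^{-1}\Big[a_X\big((Bv)^2-Xv^2-3v_x^2+\tfrac43v^3\big)-2a_Yvq\Big]+t^{-3}a_{XXX}v^2 .
\]
Since $a_Y=a^\sharp-\frac Y2a_X$ and $(Bv)^2+Yvq-Xv^2=q^2-sv^2$, we obtain
\[
\frac d{dt}\cJ(t;v)=\frac1t\int-2F''\Pi+a_X\big(q^2-3v_x^2-sv^2+\tfrac43v^3\big)-2a^\sharp vq\,dz+O(t^{-9/8}).
\]
Now use \eqref{CS}, $\mu q^2=\frac\mu2\Pi+\frac\mu6v^3$ and $\mu\les a_X$. With $g=2F''-\mu/2\ge0$, this gives
\begin{equation}\label{dJ}
\frac d{dt}\cJ(t;v)\le-\frac1t\int g\,\Pi-\frac1t\int a_X\big(3v_x^2+\tfrac12c_0v^2-C|v|^3\big)+O(t^{-9/8}).
\end{equation}

Consider the second integral. The support of $a_X$ is at distance at least $r_0t/2$ from every $z_k$. Write $v=R-L_{\ka_n}R+H_{\ka_n}\e$. By \eqref{trace} and \eqref{Rlow}, the $L^2_x$ norm of $v$ on this support is $O(r_1+T^{-3/8})$, uniformly in $y$. Also, for each $y$,
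\[
\sup_xa_Xv^2\les\int a_X(v^2+v_x^2)\,dx+t^{-1}\int v^2dx .
\]
Therefore
\[
\int a_X|v|^3\les(r_1+T^{-3/8})\Big(\int a_X(v^2+v_x^2)+t^{-1}\Big).
\]
For small $r_1$ and large $T$, the second term on the right of \eqref{dJ} is thus at most $Ct^{-2}$.

It remains to show that
\begin{equation}\label{gPi}
\int_{t_n}^{t'}\int g\,\Pi\,dz\,\frac{dt}t\ge-Ct_n^{-\nu}.
\end{equation}
Where $|Y|\ge t_n^\nu$, we have $g\les t_n^{-2\nu}$ and $\Pi\ge-|v|^3$, so this region is harmless. Cover the rest by a smooth partition of unity in $Y$, with $O(t_n^{3\nu})$ pieces of length $\sim t_n^{-2\nu}$ centered at points $Y^i=O(t_n^\nu)$. Let $g_i$ be the corresponding pieces of $g$. Replacing $q$ by $Bv+\frac12Y^iv$ on the support of $g_i$ changes the spatial integral by $O(t_n^{-\nu})$ in total.

For each $i$, apply the boost \eqref{boost} with $b=-Y^i/2$. It commutes with $H_{\ka_n}$ and turns $Bv+\frac12Y^iv$ into $B\tilde v$. The new solution has norm $\cM\les t_n^\nu$. Recall that $|X|\les\bka Y^2$ on the support of $\mu$. Hence, in the new space-time variables, $(t_n/t)g_i$ has Lipschitz constant $O(t_n^{5\nu-1})$. Proposition \ref{pressure} applies to a constant multiple of this weight, with $D=t_n^{1/2}$. The sum over $i$ of the contributions to \eqref{gPi} is at least
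\[
-Ct_n^{3\nu}\big(t_n^{6\nu-\theta_1/2}+t_n^{-1/2}\big)\ge-Ct_n^{-\nu}.
\]
This proves \eqref{gPi}, and hence \eqref{step1}.

\medskip\noindent\emph{Step 2. Low frequencies evolve almost linearly.}
Let $u^{\rm lin}(t)=U(t-T)u(T)$. Let $L$ be a real, even, bounded multiplier in $\xi$, supported in $|\xi|\le8\ka_n$. We claim that
\begin{equation}\label{low}
\norm{\om(y/t_n)^{1/2}L(u-u^{\rm lin})(t)}_2\les t_n^{-1/16}\qquad(T\le t\le t_{n+1}).
\end{equation}
The function $d=L(u-u^{\rm lin})$ vanishes at time $T$. It solves the linear equation with forcing $-L\pd_x(u^2)$, whose $L^2_x$ norm is $O(\ka_n^{3/2}\norm u_{L^2_x}^2)$. By \eqref{trace}, $\norm d_2\les t_n\ka_n^{3/2}=t_n^{-1/8}$. Computing as in \eqref{yflux}, and using \eqref{trace} and \eqref{wbound},
\[
\Big|\frac d{dt}\int\om(y/t_n)d^2\Big|\les t_n^{-1}\norm d_2\norm{Bd}_2+\ka_n^{3/2}\les t_n^{-9/8}.
\]
This gives \eqref{low}.

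We also note three bounds for $t\in[t_n,t_{n+1}]$. First, $|\cJ(t;f,h)|\les\norm f_{\cE_t}\norm h_{\cE_t}$. Second, if $\hat f$ is supported in $|\xi|\le4\ka_n$, then
\begin{equation}\label{loc}
\cJ(t;f,h)=\cJ(t;f,L_{4\ka_n}h)+O\big(t_n^{-1/4}\norm f_2\norm h_2\big).
\end{equation}
Indeed, only $a$ depends on $x$, and its commutator with $L_{4\ka_n}$ has norm $O((\ka_nt_n)^{-1})$. Third, if $\hat h$ is supported in $|\xi|\ge\ka_n$, then
\begin{equation}\label{asym}
|\cJ(t;f,h)|\les\norm{\om(y/t)^{1/2}f}_2\norm h_{\cE_t}.
\end{equation}
This follows from $\int F'hBf=\int f\,(F'Bh+t^{-1}F''\pd_x^{-1}h)$.

\medskip\noindent\emph{Step 3. The jumps.}
For $n\ge1$ put
\[
\Delta_n=H_{\ka_n}-H_{\ka_{n-1}},\qquad\Delta_n'=L_{4\ka_n}(H_{\ka_n}+H_{\ka_{n-1}}).
\]
Their symbols are supported in $\ka_n\le|\xi|\le4\ka_n$ and $\ka_n\le|\xi|\le8\ka_n$, respectively. By \eqref{loc}, \eqref{asym} and \eqref{low},
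\[
\cJ(t_n;v^n)-\cJ(t_n;v^{n-1})=\cJ(t_n;\Delta_nu,v^n+v^{n-1})
=\cJ(t_n;\Delta_nu^{\rm lin},\Delta_n'u^{\rm lin})+O(t_n^{-1/16}).
\]
By \eqref{wbound}, the main term is $O(\norm{\Delta_nu(T)}_{\cE_T}\norm{\Delta'_nu(T)}_{\cE_T})$. Functions with disjoint supports in $\xi$ are orthogonal in $\cE_T$, and the supports above have bounded overlap. So, by \eqref{init} and \eqref{Rlow}, the sum of the absolute values of all the jumps is at most
\[
C\norm{1_{|D_x|\le8\ka_0}u(T)}_{\cE_T}^2+CT^{-1/16}\les\al_*^2 .
\]

\medskip\noindent\emph{Step 4. Removing the cut-off.}
Let $t\in[t_n,t_{n+1}]$ and $t<T^*$, and let $L$ be as in Step 2. By \eqref{low}, \eqref{wbound}, \eqref{init} and \eqref{Rlow},
\[
\norm{\om(y/t)^{1/2}Lu(t)}_2\les\al_*,\qquad\norm{BLu(t)}_2\les\norm{\e(t)}_\cE+\al_* .
\]
Since $\cJ(t;u)-\cJ(t;v^n)=\cJ(t;L_{\ka_n}u,u+v^n)$, the bound \eqref{loc} gives
\[
|\cJ(t;u)-\cJ(t;v^n)|\les\al_*^2+\al_*\norm{\e(t)}_\cE .
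\]
Use this at the times $T$ and $t$, and add the estimates of Steps 1 and 3. As $\sum_nt_n^{-\nu}\les T^{-2\theta_0}$, the lemma follows.
\end{proof}

\subsection{Energy decomposition}

\begin{proof}[Proof of Lemma \ref{energy}]
Let
\[
\Lambda(f,h)=\int f_xh_x+(Bf+F'f)(Bh+F'h)+mfh,
\]
so that $\cG=\Lambda(u,u)-\frac23\int u^3$. At $z=z_k$, the weights $F'$ and $m$ equal $-\beta_k$ and $c_k+\delta e_k+\gamma_k(t)$. By Lemma \ref{weights}(i), elsewhere they differ from these values by $O((|z-z_k|/t)^{1/2})$. Since $|z|^{1/2}\bka z^{-2}\in L^2$, equation \eqref{Qeq} gives
\[
\Lambda(R_k,h)=\int R_k^2h+(\delta e_k+\gamma_k(t))\int R_kh+O(t^{-1/2}\norm h_\cE).
\]
Use this with $h=R$ and $h=\e$ in the identity
\[
\cG=\Lambda(R,R)-\tfrac23\int R^3+2\Lambda(R,\e)-2\int R^2\e+\mathcal Q_t(\e)-\tfrac23\int\e^3 .
\]
For $j\ne k$, the product $R_jR_k$ is $O(t^{-1})$ in $L^1\cap L^2$. The lemma follows.
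\end{proof}

\subsection{Lower bound for the quadratic form}

We first recall the case of one lump. Let $Q=Q_{0,1}$ and
\[
\mathcal L=-\pd_x^2+B^2+1-2Q .
\]
The essential spectrum of $\mathcal L$ is $[1,\infty)$. Liu and Wei \cite{LW} proved that $\mathcal L$ has exactly one negative eigenvalue, which is simple, and that its kernel is spanned by $Q_x$ and $Q_y$. At $c=1$ we have $\mathcal L\,\pd_cQ_{0,c}=-Q$, and $\int Q\,\pd_cQ_{0,c}>0$ because $\int Q_{0,c}^2=c^{1/2}\int Q^2$. By the standard argument of \cite{W86}, $\mathcal L$ is coercive in $\cE$ on the orthogonal complement of $Q$, $Q_x$, $Q_y$.

After scaling and boosting, we get constants $\lambda_0,C_0>0$, depending only on the $(b_k,c_k)$, with the following property. If $|\beta-b_k|\le1$, $h\in\cE$ and $\int h\nabla Q_{\beta,c_k}=0$, then
\begin{equation}\label{gap}
\int h_x^2+(Bh-\beta h)^2+(c_k-2Q_{\beta,c_k})h^2\ge\lambda_0\norm h_\cE^2-C_0\Big(\int hQ_{\beta,c_k}\Big)^2 .
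\end{equation}

\begin{proof}[Proof of Lemma \ref{coer}]
Take $\delta<\lambda_0/2$ and $C_1=C_0$. We may replace $m$ by $\min(m,\bar m)$, where $\bar m$ is a constant exceeding the values of $m$ on the discs of Lemma \ref{weights}(ii). Since $F'$ is bounded and $m\ge c_0$, we then have $\Lambda(f,f)\sim\norm f_\cE^2$, uniformly in $t$.

Suppose that the lemma fails. Then there are times $t_i\to\infty$, points $z_k^i$ with $|z_k^i/t_i-V_k|\le r_1$, and functions $\e_i$ satisfying the orthogonality conditions, such that
\[
\norm{\e_i}_\cE=1,\qquad\limsup_i\Big[\mathcal Q_{t_i}(\e_i)+C_1\sum_kn_k^2\Big]\le0 .
\]
Pass to a subsequence along which $\beta_k^i\to\beta_k$, $m(z_k^i/t_i)\to m_k\ge c_k-\delta$, and $\e_i(\cdot+z_k^i)\rightharpoonup h_k$ weakly in $\cE$. Then $\int h_k\nabla Q_{\beta_k,c_k}=0$. Put
\[
\tilde\e_i=\e_i-\sum_kh_k(\cdot-z_k^i).
\]
Since $|z_j^i-z_k^i|\to\infty$ for $j\neq k$, we have $\tilde\e_i(\cdot+z_k^i)\rightharpoonup0$ for each $k$. The translated weights are bounded and converge locally uniformly to constants, and the embedding $\cE\subset L^2_{\rm loc}$ is compact. Therefore
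\[
\mathcal Q_{t_i}(\e_i)=\sum_k\int(\pd_xh_k)^2+(Bh_k-\beta_kh_k)^2+(m_k-2Q_{\beta_k,c_k})h_k^2+\Lambda(\tilde\e_i,\tilde\e_i)+o(1),
\]
and $n_k\to2\int h_kQ_{\beta_k,c_k}$. By \eqref{gap}, every $h_k$ vanishes and $\tilde\e_i\to0$ in $\cE$. This contradicts $\norm{\e_i}_\cE=1$.
\end{proof}

\subsection{The $K$-lump solutions}

\begin{proof}[Proof of Corollary \ref{cor}]
In our normalization, the solutions of \cite{MZBIM,SA} are $\cU=6\,\pd_x^2\log\det\mathsf M$. Here $\mathsf M$ is the $2K\times2K$ matrix
\[
\mathsf M_{jj}=x+p_jy+p_j^2t+d_j,\qquad\mathsf M_{jl}=\frac{2\sqrt3\,i}{p_j-p_l}\quad(j\ne l),
\]
with $p_k=b_k+i\sqrt{c_k}$, $p_{K+k}=\overline{p_k}$, $d_k\in\mathbb C$ and $d_{K+k}=\overline{d_k}$. They are smooth and $O(\bka z^{-2})$ for fixed $t$, so $\cU(0)\in\cE_1$.

Write $\mathsf M=\mathsf D+\mathsf C$, where $\mathsf D$ consists of the $2\times2$ blocks with indices $\{k,K+k\}$, and $\mathsf C$ is constant. The $k$-th block generates the lump $Q_{b_k,c_k}(\cdot-\bar z_k-tV_k)$ for some fixed $\bar z_k\in\R^2$. Its inverse, and the derivatives of its inverse, are $O(\varrho_k)$, where $\varrho_k=\bka{z-\bar z_k-tV_k}^{-1}$. The diagonal blocks of $\mathsf D^{-1}\mathsf C$ vanish. So $\det(1+\mathsf D^{-1}\mathsf C)-1$ and its derivatives are $O(\sum_{j\ne k}\varrho_j\varrho_k)$, which tends to $0$ in $L^2\cap L^\infty$ as $|t|\to\infty$. Hence
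\begin{equation}\label{asymp}
\norm{\cU(t)-\Sigma(t)}_\cE\to0\quad(|t|\to\infty),\qquad\Sigma(t):=\sum_kQ_{b_k,c_k}(\cdot-\bar z_k-tV_k).
\end{equation}

Fix $\al<\al_0$ with $A_0\al\le\epsilon/2$. We claim that \eqref{data} holds with $z_k^0=\bar z_k+TV_k$, if $T$ is large and then $\al'$ is small. For the $\cE$ norm this follows from \eqref{asymp} and the continuity of the flow. The same is true of the weighted norm on $|y|\le dT$, for any fixed $d$.

For the remaining region, apply \eqref{yflux} on $[0,T]$ with $h=\om(y/T)\big(1-\chi(2y/(dT))\big)$. This gives
\[
\int_{|y|\ge dT}\om(y/T)\,u(T)^2\le\int_{|y|\ge dT/2}\om(y)\,u(0)^2+C\,\frac{\om(d)}d .
\]
The right side is small if $d$ is large, then $T$ is large and $\al'$ is small. For large $d$, the contribution of $\Sigma(T)$ to this region tends to $0$ as $T\to\infty$. This proves the claim.

Theorem \ref{main} now gives the estimate for $t\ge T$. The case $t\le-T$ follows from the symmetry $u(t,z)\mapsto u(-t,-z)$, and the case $|t|\le T$ from the continuity of the flow.
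\end{proof}

\end{document}
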